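# Localization at every disorder strength in infinite 2D lattices of different geometry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Anderson Hamiltonian on the honeycomb, triangular, and square lattices has no extended states at any nonzero disorder. The site energies may be uniform, or may have any density that is Lipschitz on a bounded interval and positive inside it. Almost surely the spectrum is pure point and the eigenfunctions decay exponentially. Dynamical localization holds away from the two spectral edges. It follows that the distance parameter of the spectral approach to delocalization tends to zero, so the transitions inferred from finite simulations do not occur in the infinite crystal. The best earlier result gave pure point spectrum for the square lattice with uniform disorder, without a decay rate. Our geometric tool is a resonant cell built from mirror lines, which all three lattices possess.

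# I. INTRODUCTION

Random site energies can stop a wave from travelling through a crystal [1]. In 1D this happens for any amount of disorder [2], and in every dimension it happens when the disorder is strong [3], [4]. The weakly disordered 2D crystal is the borderline case. Scaling theory predicts that all its states are localized [5]. The question is of particular interest for the honeycomb lattice, which describes graphene, and for the triangular lattice, which is often used as its analogue.

The spectral approach [6] tests for extended states by measuring the distance from a fixed vector to the orbit of another vector under the Hamiltonian. Kostadinova et al. [7] computed this distance for 4500 iterations and extrapolated it. They concluded that extended states exist for disorder $W\le0.75$ on the honeycomb and triangular lattices, and for $W\le0.95$ on the square lattice.

A recent preprint of OpenAI [8] proves that the square lattice with uniform disorder has pure point spectrum for every $W>0$. It asserts neither exponential decay of eigenfunctions nor dynamical localization. To our knowledge, the honeycomb and triangular cases have remained open.

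In this paper we settle all three geometries, for a class of densities containing the uniform one, and we obtain exponential decay. The plan of the proof is that of [8]:

- measure transport by the Dirichlet energy of a scattering matrix;
- remove absorbing sites by Cauchy averaging, using a hierarchy of rare resonant cells;
- force the limiting energy to vanish by an adaptive variation, logarithmic capacity, and subharmonicity;
- pass to fractional moments.

The absorbing sites are voltage probes in the sense of Büttiker [9]. We use no theorem of [8] and prove each step here. The main new ingredients are a cell built by reflection and a comparison of ensembles in total variation.

Sec. II states the theorem and collects the tools. Sec. III contains the proof. Sec. IV compares the three lattices and revisits the numerical evidence. Sec. V lists what remains open.

# II. THEORETICAL BACKGROUND

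## A. Formulation of the Anderson problem

Let $A$ be the adjacency operator of the honeycomb, triangular, or square lattice, and let

$$H=A+V. \tag{1}$$

The site energies $V_a$ are independent with a common density $\rho$. We assume that $\rho$ vanishes outside a compact interval $J$, is Lipschitz on $J$, and is positive in the interior of $J$. The model of [7] is the uniform law on $[-W/2,W/2]$, up to a sign and an additive constant in $H$.

The spectrum of $H$ lies in the interval $\Sigma=\operatorname{spec}(A)+J$. The distance parameter of the spectral approach is

$$D^n=\operatorname{dist}\big(v_1,\ \operatorname{span}\{\delta_0,H\delta_0,\dots,H^n\delta_0\}\big). \tag{2}$$

**Theorem.** *Let $p=10^{-3}$. On each of the three lattices, and for each compact interval $I$ in the interior of $\Sigma$, there are $C,c,\eta_0>0$ such that*

$$\mathbb E\,|\langle\delta_x,(H-E-i\eta)^{-1}\delta_y\rangle|^p\le Ce^{-c|x-y|}\qquad(E\in I,\ 0<\eta<\eta_0). \tag{3}$$

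*Moreover:*

1. *Almost surely $H$ has pure point spectrum with exponentially decaying eigenfunctions.*
2. $\mathbb E\sup_t|\langle\delta_x,e^{-itH}1_I(H)\delta_y\rangle|\le Ce^{-c|x-y|}$.
3. *Almost surely $D^n\to0$ for every vector $v_1$.*

## B. Absorbing sites and scattering

Until Sec. III E we fix $E$ in the interior of $\Sigma$ and wrap the lattice on a finite torus. Give each site an absorption $\gamma_a\in(0,2]$, and put

$$\mathcal L=H-E-i\gamma,\qquad G=\mathcal L^{-1},\qquad S=1+2i\gamma^{1/2}G\gamma^{1/2}.$$

The matrix $G$ is symmetric and $\operatorname{Im}G=G^*\gamma G$. Hence $S$ is symmetric and unitary, and $\|\gamma^{1/2}G\gamma^{1/2}\|\le1$. The energy of real scalar or vector data $u$ is

$$\mathcal E(u)=\tfrac12\sum_{a,b}|S_{ab}|^2|u_a-u_b|^2=\sum_a|u_a|^2-\sum_{a,b}|S_{ab}|^2\,u_a\cdot u_b. \tag{4}$$

We write $\mathcal E(u,u')$ for the associated bilinear form. To *blacken* a site means to replace its diagonal entry of $\mathcal L$ by $-i$.

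We use two standard facts.

**(A)** If $\omega$ is the diagonal entry at $z$, then $G_{zz}=1/(\omega+\zeta)$ with $\operatorname{Im}\zeta\le0$. As $\omega$ varies, every entry of $G$ is an affine function of $G_{zz}$. Also $\int\operatorname{Im}G_{zz}\,dV_z=\pi$.

**(B)** [10, Lemma 3.1] If $\operatorname{Im}Z\le0$, then

$$\big|\{t\in\mathbb R:\|M_1(t+Z)^{-1}M_2\|_{\rm HS}>\lambda\}\big|\le C\|M_1\|_{\rm HS}\|M_2\|_{\rm HS}/\lambda .$$

In particular, if $V_a,V_b$ are independent with bounded densities on $J$, then $\mathbb P(|G_{ab}|>\lambda)\le C/\lambda$, whatever the other entries are.

We shall need to shift many site energies at once without leaving $J$. For this we give each site a *mark* $m\in\{0,1\}$. Fix $\alpha>0$ with $12\alpha^{1/4}\le\frac12$. Choose a Lipschitz function $0\le\rho_1\le(1-\alpha/2)\rho$, supported in the interior of $J$, with $\int\rho_1\ge1-\alpha$.

A site is *typical* if $(V,m)$ has density $\rho_1(v-b)$ on $m=1$ and density $\rho(v)-\rho_1(v-b)$ on $m=0$. The small offset $b$ is zero except in Sec. III E. The energy of a typical site has law $\rho$, and its conditional densities given the mark are bounded and of bounded variation.

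**(C)** Changing $b$ by $\Delta$ changes the density on $m=0$ by $O(\Delta)$, on a set where that density is bounded below. The resulting likelihood ratio has second moment $1+O(\Delta^2)$. The same holds for the law of $V+\Delta m$ relative to $\rho$.

**Lemma 1** (cf. [8]). *Let $\Phi$ be the minimum of $\mathcal E$ over a finite family of data. Lower the absorption at one site by $k<\gamma_z$, and add to $V_z$ an independent Cauchy variable of width $k$. Then the mean of $\Phi$ does not increase.*

*Proof.* Take one datum $u$ and subtract a constant so that $u_z=0$. For $a,b\ne z$ we have $G_{ab}=G^0_{ab}+g_ag_bG_{zz}$, with $G^0$ and $g$ independent of $\omega$. By (4),

$$\mathcal E(u)=\text{const}+\operatorname{Re}(\text{const}\cdot G_{zz})-4|G_{zz}|^2\Big|\sum_{a\ne z}\gamma_a|g_a|^2u_a\Big|^2 .$$

This is bounded and superharmonic in the lower half of the $\omega$ plane, and so is $\Phi$. Hence $\Phi$ dominates its Poisson integrals. ∎

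**Lemma 2** (Combes–Thomas estimate [11]). *Let $\gamma\ge\tau$ on a set $\Gamma$. Let $\vartheta\ge0$ change by at most $c_0\tau$ along edges inside $\Gamma$ and be constant along all other edges, where $c_0$ is a small constant. If $\mathcal L\psi=0$ wherever $\vartheta>0$, then*

$$\sum_a\gamma_a(e^{\vartheta_a}-1)^2|\psi(a)|^2\le\tau\sum_{a\in\Gamma}|\psi(a)|^2 .$$

*Proof.* Put $f=e^\vartheta-1$. The imaginary part of $\langle f^2\psi,\mathcal L\psi\rangle=0$ bounds the left side by the sum over edges of $|f_a^2-f_b^2||\psi(a)\psi(b)|$. This is at most $Cc_0\tau\sum_\Gamma(f^2+1)|\psi|^2$, and the $f^2$ term can be absorbed. ∎

In particular, inside a region where $\gamma\ge\tau$ we have $|G_{ab}|\le C\tau^{-1}e^{-c\tau|a-b|}$. By the resolvent identity, the influence of distant entries decays at the same rate.

**Lemma 3.** *Consider an annulus of typical sites with width $s$ and diameter $O(s)$. Except with probability $Ce^{-cs}$, there is a cutoff $\chi$ equal to $1$ inside and $0$ outside, varying only in the middle third of the annulus, with the following property. It changes by at most $C/s$ along edges joining two marked sites, and it is constant along all other edges.*

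*Proof.* If fewer than half the edges of a self-avoiding path of length $k$ join marked sites, then at least $k/4$ of its sites are unmarked. This has probability at most $2^{k+1}\alpha^{k/4}$, and there are at most $6^k$ paths from each site. So every crossing of the middle third contains $cs$ marked edges, except with the stated probability. Take for $\chi$ the rescaled and truncated distance that counts marked edges. ∎

**Lemma 4.** *Let $y_0,\dots,y_k=y$ be an induced path with $k\le C_1h$, where $h$ is large and $y$ is black. Suppose the energies at the other sites of the path, and at all its neighbors, are independent in $J$ with densities at most $e^{C_1h}$. If $x$ is none of these sites, then*

$$|G_{xy}|\ge e^{-Ch^2}|G_{xy_0}|$$

*except with probability $e^{-h}$.*

*Proof.* Let $\omega$ be the diagonal entry at $y_0$, and let $g$ be the value of $G_{yy_0}$ when $y_0$ is blackened. By (A), the ratio $G_{xy}/G_{xy_0}$ is affine in $\omega$ and equals $(\zeta-i)g$ at $\omega=-\zeta$. If its modulus is below $ct|g|$ for some $V_{y_0}\in J$, with $t<1$, then its slope is at least $c|g|$. So this happens only on a set of length $Ct$.

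It remains to bound $g$ from below. As a function of any other diagonal entry $\omega$, it has the form $\ell(\omega)/(\omega+\zeta)$ with $\ell$ affine. For $T\ge1$ and bounded $\omega$ we have $|\omega+\zeta|\le C|\zeta-iT|$. Hence $|g(\omega)|\ge ct|g(-iT)|$ outside a set of energies of length $CTt$.

Apply this site by site, with $T=1$ on the path and $T=C3^k$ on its neighbors. At the end, the Schur complement on the path is $A_{\rm path}-i+O(3^{-k}/C)$. The corner entry of its inverse has modulus at least $\frac12 3^{-k-1}$. There are $O(h)$ steps, so $t=e^{-C'h}$ with $C'$ large proves the claim. ∎

# III. RESULTS

## A. Resonant cells

### 1. Mirror walls

Each lattice has reflection lines that no edge crosses, except by touching them at a site. On the square and triangular lattices these are the lattice lines. On the honeycomb lattice they are the lines containing bonds.

Widely spaced lines of this kind cut the plane into congruent squares or equilateral triangles. For the honeycomb we place the corners at centers of hexagons. Sites on the lines form the *walls*. The sites strictly inside one square or triangle form a connected graph, which we call a *chamber*. Different chambers are not adjacent.

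**Lemma 5.** *A sufficiently large chamber $\mathcal C$ carries a potential $V^0$, with values in the interior of $J$, for which $E$ is a simple eigenvalue of $A_{\mathcal C}+V^0$. The eigenvector has no zeros. Near the middle of each side there is a wall site such that the eigenvector has nonzero sum over its neighbors in $\mathcal C$.*

*Proof.* Choose $v$ in the interior of $J$ with $E-v\in\operatorname{spec}(A)$. A large chamber contains a finitely supported approximate eigenvector of $A$. So $A_{\mathcal C}+v$ has an eigenvalue as close to $E$ as we wish.

The polynomial $Q(V)=\det(A_{\mathcal C}+V)$ is irreducible. Indeed, it has degree one in each variable, so a factorization would separate two adjacent sites $a,b$ and give $\partial_aQ\,\partial_bQ=Q\,\partial_a\partial_bQ$. But the difference of the two sides is the square of the $(a,b)$ minor, which is a nonzero polynomial.

Therefore $\{Q=\partial_aQ=0\}$ has codimension at least two, and its translates by constant potentials form a null set. So for almost every $V$ all eigenvectors are free of zeros, and hence all eigenvalues are simple. Choose such a $V$ close to $v$, and add a small constant to make $E$ an eigenvalue.

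Finally, a zero-free vector $\varphi$ is an eigenvector for the potential $E-(A_{\mathcal C}\varphi)/\varphi$, as in [2]. A small change of $\varphi$ makes the required sums nonzero. ∎

Fix such a chamber, large enough to contain many lattice layers. Extend its eigenvector by odd reflection to a function $\varphi^0$ that vanishes on the walls.

From now on we use coordinates along two wall directions, with the side of a chamber as the unit. "Square" refers to these coordinates, and $\|\cdot\|$ is their maximum norm.

A *block* $B$ is a square of side $L$ made of chambers. Its *core* $B^\circ$ is the closed concentric square of side $L-2$, and $B\setminus B^\circ$ is its *margin*. Let $U$ and $U'$ be the concentric squares of sides $L+\frac12$ and $L+1$. The *root* $x$ is a chamber site near the center.

For each site $z$ choose a point $\pi(z)$ at bounded distance from $z$, so that $\pi(z)=\pi(z')$ whenever $z,z'$ are mirror images adjacent to a common wall site. This is possible because chains of such pairs stay next to one wall site or one corner. For a small fixed $\varepsilon>0$, define

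$$\varphi(z)=\text{const}\cdot e^{-\varepsilon\|\pi(z)-x\|}\varphi^0(z)\,1_{B^\circ}(z),\qquad \varphi(x)=1 .$$

On the chamber sites of the core put $V^*=E-(A\varphi)/\varphi=V^0+O(\varepsilon)$. In each chamber, $E$ is then a simple eigenvalue with eigenvector $\varphi$ and a uniform spectral gap. At inner wall sites, mirror images cancel. Therefore, with $\theta=e^{-\varepsilon L/2}$,

$$(A+V^*-E)\varphi\ \text{ is supported on the outer walls of }B^\circ\text{ and is }O(\theta). \tag{5}$$

Set

$$\sigma=\theta^{3/2},\qquad h=L^{1/4},\qquad \delta_z=e^{-h}\theta^2/\varphi(z)^2 .$$

An *open cell* is the following law on $B$.

- The root has energy $V_x^*$ and absorption $\sigma$.
- Every other chamber site of the core has an energy uniform within $\delta_z$ of $V_z^*$, and absorption at most $\theta^{10}$.
- These sites and the root are unmarked. All other sites, including all walls, are typical.

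A *closed cell* differs only at the root. There the absorption is that of the other chamber sites. The energy is Cauchy with center $V_x^*$ and width $\sigma$, conditioned on a fixed small interval around $V^*_x$. A closed cell has density at most $e^{CL^3}$ relative to a typical block.

From here on $L$ is large, and $X\lesssim Y$ means $X\le CL^CY$.

### 2. Coupling of the root to its surroundings

**Lemma 6.** *Let $B$ be an open cell, let $y\in U\setminus B^\circ$ be black, and let the other sites of $U'\setminus B^\circ$ be typical. Whatever lies outside $U'$,*

$$|G_{xy}|\ge\theta\sigma^{-1}e^{-Ch^2}$$

*except with probability $e^{-ch}$.*

*Proof.* Let $\psi=G\delta_{z_0}$ with $z_0\in B^\circ$. Suppose $|\psi|\le P$ on the walls of $B^\circ$, where $P\ge1$. Put

$$e=P+\|(V-V^*-i\gamma)\psi\|,$$

with the norm taken over the chamber sites of the core.

The spectral gap gives $\psi=a_{\mathcal C}\varphi+O(e)$ in each chamber $\mathcal C$. For adjacent chambers, the equation at the wall site of Lemma 5 gives

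$$|a_{\mathcal C}-a_{\mathcal C'}|\max_{\mathcal C}|\varphi|\le Ce .$$

Sum this along a straight chain of $O(L)$ chambers starting at the root. Along the chain $|\varphi|$ is, up to a constant, at least as large as at its end. We obtain $|\psi-\psi(x)\varphi|\le CLe$ on the core.

Since $\delta_z\le Ce^{-h}$, $\delta_z|\varphi(z)|\le C\theta$ and $\sigma\le\theta$, it follows that $e\lesssim P+e^{-h}e+\theta|\psi(x)|$. Hence

$$|\psi-\psi(x)\varphi|\lesssim P+\theta|\psi(x)| . \tag{6}$$

Now pair $\mathcal L\psi=\delta_{z_0}$ with $\varphi$, and use (5) and (6):

$$|\varphi(z_0)+i\sigma\psi(x)|\lesssim\theta P+\theta^2|\psi(x)| . \tag{7}$$

By (B), all entries of $G$ between wall sites of the core are at most $P=e^{\varepsilon h/2}$, except with probability $e^{-ch}$. Choose a chamber site $y_0$ at depth about $h$ in the core and at distance $O(h)$ from $y$. Then $|\varphi(y_0)|\asymp\theta e^{\varepsilon h}$.

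If $z_0$ is a wall site, (7) gives $|\psi(x)|\lesssim\theta P/\sigma$, and then (6) gives $|G_{y_0z_0}|\lesssim P$. We may therefore apply (7) with $z_0=y_0$ and with $L^CP$ in place of $P$. This yields $|G_{xy_0}|\ge\theta/\sigma$.

Join $y_0$ to $y$ by an induced path of length $O(h)$ that stays in $U'$ together with its neighbors. All densities near the path are at most $e^{Ch}$, so Lemma 4 finishes the proof. ∎

## B. Error estimates

Partition the torus into blocks, all of side $L$ or all of side $8L$. In the second case each block consists of 64 sub-blocks of side $L$. In the first case a block is its own only sub-block.

Write $\gamma=w+\beta m$. Here $\beta\in[0,1]$ is a deterministic *extra absorption*, and $w\in[e^{-CL^4},1]$ is the *base absorption*.

A *state* is a product over blocks of laws $P_B$ for $(V,m,w)$. We require that on each margin the pairs $(V,m)$ are typical and independent of all other variables.

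The state has *rates* $q_B$ if, for every sub-block, $P_B$ dominates $cq_B$ times the following law: an open cell in that sub-block, typical sites elsewhere, and $w$ equal off the root to a constant $w_B\le\theta^{10}$. Rates of touching blocks must differ by at most a factor of two.

Fix data $u$, and let $o_B$ be the oscillation of $u$ over the blocks at most two steps from $B$. Write $\psi_b=G\delta_b$, and write $\psi_b^Y$ for the same column when a set $Y$ is blackened. Define

$$\mathcal N(Y)=\sum_{b\notin Y}\gamma_b\,|u_b-u_Y|^2\,\|\psi_b^Y\|^2_{\ell^2(Y)},$$

where $u_Y$ is the value at a fixed site of $Y$. This quantity depends only on the exterior of $Y$.

We have $\sum_b\gamma_b\|\psi^Y_b\|^2_{\ell^2(Y)}\le|Y|$. So moving the reference site near $B$, or omitting sources near $B$, costs only a factor of two and an additive term $\lesssim o_B^2$. We suppress such additive terms in Lemma 7 and in the proof of Lemma 8.

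**Lemma 7.** *Let $Y=U$ or $U'$. In (a) and (b), average only over the typical sites of $Y\setminus B^\circ$, with all other entries arbitrary.*

*(a) $\mathbb E\,\mathcal N(y)\lesssim\mathcal N(Y)$ for every $y\in Y$.*

*(b) $\mathcal N(Y)\lesssim\sum_{y\in Y\setminus B^\circ}\mathbb E\,\mathcal N(y)$.*

*(c) Let $\Phi$ be the minimum of $\mathcal E$ over finitely many data $u'$ with $|u'_a-u'_b|\le C|u_a-u_b|$. There is a quantity $\Phi_0$, depending only on the exterior of $U$, such that*

$$\mathbb E|\Phi-\Phi_0|\lesssim\mathcal N(U)$$

*for arbitrary real energies in $B$. Here the average is over $U\setminus B$.*

*Proof.* Let $I=B^\circ$ in (a) and (b), and let $I=B$, $Y=U$ in (c). Put $O=Y\setminus I$. Let $\chi$ indicate the sites neither in $I$ nor adjacent to it. For $b\notin Y$, comparing the two equations gives

$$\psi_b=\chi\psi_b^Y-Gf_b,\qquad \psi_b^Y=\chi\psi_b-G^Yf_b' . \tag{8}$$

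Here $f_b$ is supported in $O$ and is a bounded linear function of $\psi_b^Y|_Y$. The vector $f_b'$ is supported in $Y$ and has norm at most $C\|\psi_b\|_{\ell^2(O)}$.

(a) Use the first identity in the system with $y$ black. For $z\in O\setminus\{y\}$, fact (A) gives $\mathbb E|G_{yz}|^2\le\mathbb E\operatorname{Im}G_{zz}\le C$. Also $|G_{yy}|\le1$.

(b) The restriction of $G^Y$ to $Y$ has norm at most one, so $\|\psi_b^Y\|_{\ell^2(Y)}\le C\|\psi_b\|_{\ell^2(O)}$. The rank-one formula gives $|\psi_b(y)|\le C(1+|G_{yy}|)|\psi_b^y(y)|$. By (B), with probability at least $\frac12$ all $|G_{yy}|$ with $y\in O$ are at most $C|O|$.

(c) Normalize each datum to vanish at the reference site, and let $G_O$ be the restriction of $G$ to $O$. Using the first identity twice gives, for $a,b\notin U$,

$$G_{ab}-G_{ab}^U=(\psi_a^U|_U)^{\mathsf T}\mathcal R\,\psi_b^U|_U,\qquad\|\mathcal R\|\le C(1+\|G_O\|).$$

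So outside $U$ the matrix $u'(S-S^U)u'$ has trace norm at most $C\|\mathcal R\|\mathcal N(U)$. Also, by $\operatorname{Im}G=G^*\gamma G$,

$$\sum_{a\in U}\gamma_a|\psi_b(a)|^2\le C(1+\|G_O\|)\,\|\psi_b^U\|^2_{\ell^2(U)} . \tag{9}$$

Consider the last expression in (4), computed with $U$ black and summed only over sites outside $U$. The two bounds show that it differs from $\mathcal E(u')$ by at most $C(1+\|G_O\|)\mathcal N(U)+C|U|o_B^2$. Let $\Phi_0$ be its minimum over $u'$. Finally, (B) and $\|G\|\le e^{CL^4}$ give $\mathbb E\|G_O\|\lesssim1$. ∎

**Lemma 8.** *In a state with rates $q_B$,*

$$\sum_Bq_B\,\mathbb E\,\mathcal N(U_B)\lesssim\theta^{-3/5}\Big(\mathbb E\,\mathcal E(u)+\sum_Bq_Bo_B^2\Big).$$

*Proof.* First let $B$ be an open cell of side $L$, and condition on the exterior of $U'$. Its root contributes

$$M=\sigma\sum_b\gamma_b|\psi_b(x)|^2|u_b-u_x|^2$$

to $\frac12\mathcal E(u)$. Fix $y\in U\setminus B^\circ$. Put $g=G^y_{xy}$ and $\kappa=\theta\sigma^{-1}e^{-Ch^2-h}$. Lemma 6 gives

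$$\mathbb E\min(1,\kappa/|g|)\le Ce^{-ch}.$$

*The event $|g|\ge\kappa$.* If $\omega$ is the true diagonal entry at $y$, then

$$\psi_b(x)=\psi^y_b(x)-g\,\psi_b^y(y)\,\frac{\omega+i}{1+(\omega+i)G^y_{yy}} .$$

Since $|G^y_{yy}|\le1$, the fraction has variance at least $c$ as $V_y$ varies. Hence

$$\mathbb EM\ge c\sigma\kappa^2\,\mathbb E\big[\mathcal N(y);\,|g|\ge\kappa\big],\qquad \sigma\kappa^2\ge\theta^{3/5}.$$

*The event $|g|<\kappa$.* By (8),

$$\mathcal N(y)\lesssim\mathcal N(U')\Big(1+\sum_z|G^y_{yz}|^2\Big),$$

where $z$ runs over the typical sites of $U'\setminus B^\circ$. Bound $|G^y_{yz}|^2$ by $\operatorname{Im}G^y_{zz}$ and integrate over $V_z$ first.

Under the probability measure $\pi^{-1}\operatorname{Im}G^y_{zz}\,dV_z$, fact (A) shows that $g$ is uniformly distributed on a circle, possibly degenerate. The fraction of a circle that lies within $\kappa$ of zero is at most $C\min(1,\kappa/|g'|)$, for any point $g'$ of the circle. Take $g'$ to be the value of $g$ at an independent sample of $V_z$. This gives

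$$\mathbb E\big[|G^y_{yz}|^2;\,|g|<\kappa\big]\le Ce^{-ch}.$$

Combining the two events with Lemma 7(b), we obtain

$$\mathbb E\,\mathcal N(U)\lesssim e^{-ch}\,\mathcal N(U')+\theta^{-3/5}\,\mathbb EM . \tag{10}$$

Now let $B$ have side $8L$, and fill it with typical sites. Lemma 7(a,b) gives $\mathcal N(U)\lesssim\sum_i\mathbb E\,\mathcal N(U_i)$ and $\mathbb E\,\mathcal N(U_i')\lesssim\mathcal N(U')$, where $i$ labels the sub-blocks. So (10) holds with $M$ summed over the sub-blocks.

In the given state, Lemma 7(a,b) also bounds $\mathbb E\,\mathcal N(U'_B)$ by the sum of $\mathbb E\,\mathcal N(U_{B'})$ over $B$ and the blocks touching it. Multiply (10) by $q_B$, sum over $B$, and absorb the term with $e^{-ch}$. By the definition of the rates, the root contributions add up to at most $C\,\mathbb E\,\mathcal E(u)$. ∎

**Proposition 1.** *Let $P,P'$ be states with the same $\beta$, both having rates $q_B$. Suppose the operations of Lemma 1 turn each $P_B$ into a law within total variation distance $\theta^{7/5}q_B$ of $P'_B$. Then, for $\Phi$ as in Lemma 7(c),*

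$$\mathbb E'\Phi\le\mathbb E\Phi+\theta^{3/4}\Big(\mathbb E\,\mathcal E(u)+\sum_Bq_Bo_B^2\Big).$$

*Proof.* The product of the laws $(1-t)P_B+tP'_B$ is a state with rates $q_B$. Differentiate its mean of $\Phi$ in $t$. The operations of Lemma 1 contribute a nonpositive amount.

What remains for block $B$ is a signed measure of total mass zero, so we may subtract $\Phi_0$. By Lemmas 7(c) and 8, the derivative is

$$\lesssim\theta^{4/5}\Big(\mathbb E_t\mathcal E(u)+\sum_Bq_Bo_B^2\Big).$$

Apply Gronwall's inequality to $\Phi=\mathcal E(u)$, and then integrate for general $\Phi$. ∎

## C. Removal of the absorption

Let $L_j=8^j$ and $q_j=2^{-L_j^4}$, and put $q_j'=q_j^{1000}$. Write $\mu,\nu_j^{o},\nu_j^{c}$ for a typical block, an open cell, and a closed cell of side $L_j$. For $q\le q_j$, consider the block law

$$P_j(q)=\mu+q(\nu_j^o-\nu_j^c), \tag{11}$$

with base absorption $q^4$ at every site except an open root. It is a probability law for large $j$, because $q\nu^c_j\le10^{-3}\mu$.

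A *profile* assigns to each block a power of two $q_B\in[q_j',q_j]$, with ratio at most two between touching blocks. Through (11) it defines a state with rates $q_B$.

**Proposition 2.** *If one profile is everywhere at most another, then the corresponding means satisfy*

$$\mathbb E_{\rm lower}\Phi\le\mathbb E_{\rm upper}\Phi+\theta_j^{1/2}\Big(\mathbb E_{\rm upper}\mathcal E(u)+q_j\sum_Bo_B^2\Big).$$

*Proof.* We pass from one profile to the other in $O(L_j^4)$ steps, each of which halves some of the $q_B$.

To halve $q$, first select an open root with probability $\frac12$. Lower its absorption to $(q/2)^4$ by Lemma 1. The resulting Cauchy law is within $C\sigma$ of the root law of a closed cell, so the total variation error is $C\sigma q$.

Next lower the base absorption from $q^4$ to $(q/2)^4$ at the other sites, again by Lemma 1. Cauchy convolution of width $k$ changes a density of variation $v$ by at most $C(kv)^{1/2}$ in $L^1$. Here $v\le e^{CL_j}$, so the error is at most $q^2e^{CL_j}$.

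Both errors are much smaller than $\theta_j^{7/5}q$. Proposition 1 therefore applies at each step. ∎

On a torus of side $N$, take the data

$$X(z)=\frac N{2\pi}\big(e^{2\pi iz_1/N},e^{2\pi iz_2/N}\big)\in\mathbb R^4 .$$

With $\beta=0$, let $d_j$ and $d_j'$ be the limits of $N^{-2}\mathbb E\,\mathcal E(X)$ as $N\to\infty$ for the constant profiles $q_j$ and $q'_j$. These limits exist and are finite by Lemma 2.

**Proposition 3.** *The sequences $d_j$ and $d_j'$ converge to the same finite limit $d$.*

*Proof.* Put $\epsilon_j=C\theta_j^{1/2}$. Proposition 2 gives $d_j'\le d_j+\epsilon_j(d_j+1)$.

To reach the next scale, use blocks of side $L_{j+1}$. Note that $q_{j+1}=q_j^{4096}$. Consider the laws

$$\bigotimes_{64\text{ sub-blocks}}P_j(q)\;+\;\tilde q\,(\nu^o_{j+1}-\nu^c_{j+1}),$$

now with base absorption $\max(q,q_{j+1})^4$ in every term. Starting from $q=q_j'$ and $\tilde q=0$, proceed as follows.

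1. Halve $q$ until $q=q_{j+1}^{1/2}$.
2. Raise $\tilde q$ to $q_{j+1}$. The total variation change is at most $2q^2$.
3. Halve $q$ until $q=q_{j+1}^2$.
4. Set $q=0$. The total variation change is at most $Cq_{j+1}^2$.

In the first three stages the states have rate $q$ for cells of side $L_j$. In the last they have rate $q_{j+1}$ for cells of side $L_{j+1}$. The halving errors are as before, so Proposition 1 applies to each of the $O(L_j^4)$ steps.

The final law is $P_{j+1}(q_{j+1})$. Hence $d_{j+1}\le d_j'+\epsilon_j(d_j'+1)$. Since $\sum_j\epsilon_j<\infty$, the claim follows. ∎

We record a local consequence. Put

$$\tau=q_j^4,\qquad\tau'=(q_j')^4,\qquad r=L_j\tau^{-10}.$$

From now on $o(1)$ refers to $j\to\infty$.

Where the profile equals $q_j$, Lemma 2 controls the local energy $\frac12\sum_b|S_{ab}|^2|a-b|^2$. It is $O(\tau^{-6})$. Up to a negligible error, it depends only on sites within distance $\tau^{-2}$ of $a$. By the resolvent identity, an extra absorption $\beta=O(1/r)$ changes it by $O(\tau^3)$.

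Let $u=u_0(\cdot/r)$, where $u_0$ is a fixed smooth function, either compactly supported or defined on a fixed torus. These remarks bound $\mathbb E\,\mathcal E(u)$ for the constant profile $q_j$. Proposition 2 then gives

$$\mathbb E\,\mathcal E(u)\le d\int|\nabla u_0|^2+o(1) \tag{12}$$

for every profile, uniformly in $\beta=O(1/r)$ and in the offsets $b$.

## D. The limiting energy vanishes

**Proposition 4.** $d=0$.

Suppose that $d>0$. Fix a large power of two $\Lambda$. We take $j$ large, and then $N$ large.

Tile the torus by squares of side $R=8\Lambda^2r$. Around each center $c$ call $\{r\le\|z-c\|\le\Lambda^2r\}$ the *buffer*. Use the profile that equals $q_j'$ on blocks meeting a buffer, and doubles from block to block away from them until it reaches $q_j$. Write $\mathbb E_*$ for the corresponding mean, with $\beta=0$.

Let $f_c$ be $X-X(c)$ times a Lipschitz cutoff that equals one for $\|z-c\|\le r$ and zero for $\|z-c\|\ge2r$.

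### 1. The first variation is small

For $0<\lambda\le1$, let $\Phi$ be the minimum of $\mathcal E(X+\lambda\sum_c\pm f_c)$ over all choices of signs. Proposition 2 gives

$$\mathbb E_*\mathcal E(X)\le(d+o(1))N^2 .$$

For the constant profile $q_j'$, fact (A) gives $\mathbb E\sum_{b\ne a}|S_{ab}|^2\le Cq_j'$ at each site. So the added data have energy at most $Cr^2q_j'N^2=o(N^2)$ in mean, even for the worst signs. The mean of $\Phi$ for that profile is therefore $(d+o(1))N^2$. Proposition 2 now gives

$$\mathbb E_*\Phi\ge(d-o(1))N^2 .$$

On the other hand, the best choice of signs gives

$$\Phi\le(1+C\lambda^2)\,\mathcal E(X)-2\lambda\sum_c|\mathcal E(f_c,X)| .$$

Since $\lambda$ is arbitrary, periodicity yields $\mathbb E_*|\mathcal E(f_c,X)|=o(r^2)$.

Fix one center and write $f=f_c$. Let $\tilde X$ equal $X-X(c)$ on its tile and zero elsewhere. By Lemma 2, the flux from the support of $f$ out of the tile is at most $r^Ce^{-c\tau r}$. Cauchy–Schwarz then allows us to replace $X$ by $\tilde X$:

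$$\mathbb E_*|\mathcal E(f,\tilde X)|=o(r^2). \tag{13}$$

### 2. An analytic test

The law on the buffer is within total variation distance $o(1)$ of the typical law, so we take it to be typical. Let $\Theta=m/r$ on the annulus $\Lambda r\le\|z-c\|\le2\Lambda r$, and let $\Theta=0$ elsewhere.

For the potential $V+t\Theta$, with $\operatorname{Im}t\le0$, put $S(t)=1+2iw^{1/2}G(t)w^{1/2}$. Define

$$F(t)=\operatorname{tr}\big(f\,[\tilde X,S(t)]\,S(t)^{-1}\big),$$

summed over the vector components. For real $t$ this is $\mathcal E(f,\tilde X)$ for the shifted potential.

By (C), for $|t|\le1$ the law of the shifted potential has a density whose second moment is bounded independently of $j$. So (13) gives

$$F(t)/r^2\to0\ \text{ in probability, uniformly for }t\in[-1,1]. \tag{14}$$

At $t=-i$ the shift becomes an extra absorption. Write $S_0=S(-i)$. The full scattering matrix, with the extra absorbers as separate channels, has the block form

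$$\begin{pmatrix}S_0&\mathsf U\\ \mathsf U^{\mathsf T}&\mathsf B\end{pmatrix}.$$

The resolvent identity gives

$$S(t)=S_0+z\,\mathsf U(1-z\mathsf B)^{-1}\mathsf U^{\mathsf T},\qquad z=\frac{t+i}{t-i}. \tag{15}$$

Let $\mathcal T=\|\mathsf U\|_{\rm HS}^2=\operatorname{tr}(1-S_0S_0^*)$ be the total flux into the extra absorbers. Let $Z=\{\|a-c\|<r\}$, and put

$$\mathcal E_0=\tfrac12\sum_{a,b\in Z}|(S_0)_{ab}|^2|X_a-X_b|^2 .$$

For large $j$, the following four statements hold together with probability at least $\frac12$.

(i) *Buffer sites are negligible.* By (A), the mean flux emitted by each is $O(\tau')$. Since $\tau'\le r^{-99}$, the rows and columns of $f[\tilde X,S_0]$ in the buffer have trace norm $o(1)$.

(ii) $\mathcal T\le Cd/\log\Lambda$. Take $u_0$ equal to one on the annulus and zero off the buffer, with logarithmic interpolation, so that $\int|\nabla u_0|^2\le C/\log\Lambda$. Then $\mathcal T\le\mathcal E(u)+o(1)$ by (i). Apply (12) and Markov's inequality.

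(iii) *The flux from $Z$ to sites beyond the buffer is at most $Ce^{-c\Lambda}\mathcal T$.* This follows from Lemmas 2 and 3.

(iv) $\mathcal E_0\ge dr^2/2$. The local energies in $\|a-c\|\le r/2$ have total mean $(d+o(1))r^2$. Their sum has variance $O(r^2\tau^{-16})=o(r^4)$.

By (i) and (iii),

$$\operatorname{tr}(f[\tilde X,S_0]S_0^*)=\mathcal E_0+O(rRe^{-c\Lambda}\mathcal T)+o(1),\qquad \|f[\tilde X,S_0]\|\le Cr^2 .$$

If $\mathcal T\le\frac12$, then $S_0^{-1}=S_0^*(1+\Delta)$ with $\|\Delta\|_1\le2\mathcal T$. Fixing $\Lambda$ large, we obtain $|F(-i)|\ge\mathcal E_0/2$.

Let $dP$ be the standard Cauchy law on the real line. The function $F\det S$ is bounded and analytic in the lower half-plane. We have $|\det S|=1$ on the real line and $|\det S_0|^2\ge1-\mathcal T$. Subharmonicity gives

$$\int\log\frac{|F|}{\mathcal E_0}\,dP\ge-C . \tag{16}$$

We also need an upper bound. For real $t$, write $F=\operatorname{tr}(f\tilde X)-\operatorname{tr}(fS\tilde XS^*)$ and insert (15). There are three kinds of terms.

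- The part independent of $t$ is $\mathcal E_0+O(r^2)$.
- The quadratic part is at most $CrR\|S(t)-S_0\|^2_{\rm HS}$. By unitarity its $P$-mean is at most $CrR\,\mathcal T$.
- The linear part is twice the real part of $z\operatorname{tr}(M(1-z\mathsf B)^{-1})$, for a matrix $M$ with $\|M\|_1\le CrR\,\mathcal T$.

Split $M$ into four positive matrices. For positive $M$, the function $g=\operatorname{tr}(M(1+z\mathsf B)(1-z\mathsf B)^{-1})$ has nonnegative real part in the disk. Kolmogorov's inequality [12] then gives $\int|g|^{1/2}dP\le C(\operatorname{tr}M)^{1/2}$. Altogether,

$$\int\Big(\frac{|F|}{\mathcal E_0}\Big)^{1/2}dP\le C , \tag{17}$$

with $C$ independent of $j$.

By (16) and (17), the negative part of $\log(|F|/\mathcal E_0)$ has bounded integral. Hence $|F(t)|\ge cr^2$ on at least half of $[-1,1]$, with probability at least $\frac12$. This contradicts (14) and proves Proposition 4. ∎

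## E. Exponential decay

We return to the infinite lattice. The spectral parameter is now any $E'+i\eta$ with $\eta>0$ and $|E'+i\eta-E|\le\tau'$. Fix a large constant $K$, and afterwards take $j$ large.

Divide the plane into tiles of side $r$. The *ring* of a tile $Q$ consists of the 16 tiles two steps away from it. Put $\Theta_Q=Km/r$ on this ring and $\Theta_Q=0$ elsewhere.

Let $\Omega$ be the square of side $10r^2$ around a site $x$. Let $y\notin\Omega$ and $\psi=G\delta_y$. Condition on the exterior of $\Omega$, which fixes the blackened column $\psi^\Omega$.

For the tiles within $2r$ steps of $x$, take independent variables $t_Q$, uniform on $[-1,1]$. We represent the potential as

$$V=V'+\sum_Qt_Q\Theta_Q .$$

To do so, let $b_a$ be $K/r$ times the sum of the $t_Q$ over rings containing $a$. Given all $t_Q$, sample the pairs $(V'_a,m_a)$ independently, with density $\rho_1(v)$ on $m=1$ and density $\rho(v)-\rho_1(v-b_a)$ on $m=0$. Then $V$ has exactly the required law.

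For a set $\mathcal D$ of tiles, replace $t_Q$ by $-i$ for each $Q\in\mathcal D$. Let $n(\mathcal D,Y)$ be the norm on $Y$ of the resulting column multiplied by $(Km/r)^{1/2}$.

Except with probability $Ce^{-cr}$, Lemma 3 provides a cutoff for each of these rings. We work on this event.

### 1. One step

Let $Q$ lie in the ring of some member of $\mathcal D$. If $Q\in\mathcal D$, Lemma 2 gives

$$n(\mathcal D,Q)\le Ce^{-cK}\,n(\mathcal D,\operatorname{ring}Q). \tag{18}$$

If $Q\notin\mathcal D$, we call the step *fresh*. Wrap the $5\times5$ tiles around $Q$ on a torus, with the replacements $\mathcal D\cup\{Q\}$. Let $T_Q$ be the block of its Green's matrix from the marked sites of the ring to those of $Q$, multiplied by $K/r$.

Let $v$ be the weighted column on the ring for $\mathcal D\cup\{Q\}$. By the resolvent identity, the weighted column on the ring for $\mathcal D$ is

$$v'=\big(1-(t_Q+i)(t_Q+Z)^{-1}\big)v,$$

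for a matrix $Z$ with $\operatorname{Im}Z\le0$. Multiply the column for $\mathcal D$ by the cutoff $\chi$ and apply the Green's matrix of the small torus. The weighted column on $Q$ then equals

$$T_Q\big(M-(t_Q+i)\chi\big)v' .$$

Here $M$ is the rescaled commutator $[A,\chi]$, and $\|M\|\le C$.

None of $T_Q,M,Z,v$ depends on $t_Q$. Fact (B) therefore gives

$$n(\mathcal D,Q)\le\lambda_Q\,\|T_Q\|_{\rm HS}\;n(\mathcal D\cup\{Q\},\operatorname{ring}Q),\qquad\int_{-1}^1\lambda_Q^{1/2}\,dt_Q\le C. \tag{19}$$

Next we claim that, conditionally on all the $t$ variables and uniformly in $\mathcal D$,

$$\mathbb E\|T_Q\|_{\rm HS}^{1/8}=o(1). \tag{20}$$

By (C), the real energies and marks on the small torus have a density with bounded second moment relative to a typical law with suitable offsets. It is therefore enough to show that $\mathbb E\|T_Q\|_{\rm HS}^{1/4}=o(1)$ for typical sites.

Apply (12) with $d=0$, the constant profile $q_j'$, and data equal to one on $Q$ and zero on its ring. This gives $\mathbb E\|T_Q\|^2_{\rm HS}=o(1)$ for that state.

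That state is within total variation distance $Cq_j'r^2$ of the typical one, and $\|T_Q\|_{\rm HS}\le Cr$ always. Moving the spectral parameter from $E+i\tau'$ to $E'+i\eta$ changes $T_Q$ by at most $C\tau'\|G\|_{\rm HS}\|G'\|_{\rm HS}$, where $G,G'$ are the two Green's matrices. By (B), the fourth root of this quantity has mean $O(\tau'^{1/4}r^4)=o(1)$. This proves (20).

### 2. Iteration

Let $Q_0$ contain $x$. The cutoff for its ring gives

$$|\psi(x)|\le C\sum_{z\in\operatorname{ring}Q_0}|G_{xz}|\;n(\{Q_0\},\operatorname{ring}Q_0).$$

Split the ring into its 16 tiles and apply (18) or (19). Repeat this for $r$ steps. Bound the last factor by the argument for (9), using the outer layers of $\Omega$.

By (B), the first and last factors have moments of order $6p$ bounded by $r^C$, apart from the fixed factor $\|\psi^\Omega\|_{\ell^2(\Omega)}$.

Consider one of the $16^r$ resulting sequences of tiles, and suppose it has $k$ fresh steps. Its fresh tiles are distinct.

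*The factors $\lambda_Q$.* Change measure so that the variables $t_Q$ of the fresh tiles are independent of $(V',m)$. By (C), the density has second moment at most $C_K^k$. Once $Q$ has been added to $\mathcal D$, no later factor depends on $t_Q$. So we can integrate these variables in their order of appearance, using (19). With Cauchy–Schwarz this gives

$$\mathbb E\prod\lambda_Q^{3p}\le C_K^k .$$

*The factors $T_Q$.* Given the $t$ variables, factors with disjoint $5\times5$ squares are independent. The fresh tiles fall into 25 such classes, and $75p<\frac18$. Hölder's inequality and (20) give

$$\mathbb E\prod\|T_Q\|_{\rm HS}^{3p}\le o(1)^k .$$

Another use of Hölder's inequality bounds the $p$-th moment of the term by

$$r^C\,(Ce^{-cK})^{p(r-k)}\,(C_K\,o(1))^k\,\|\psi^\Omega\|^p_{\ell^2(\Omega)} .$$

Choose $K$, and then $j$, so that each step contributes at most $1/32$.

The event on which a cutoff is missing contributes at most $r^Ce^{-cr}\|\psi^\Omega\|^p_{\ell^2(\Omega)}$, by (8), (B) and Cauchy–Schwarz. Finally, the second identity in (8), with $\chi=1$, gives $\|\psi^\Omega\|_{\ell^2(\Omega)}\le C\|\psi\|_{\ell^2(\Omega)}$. Therefore, for large $j$,

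$$\mathbb E|G_{xy}|^p\le r^Ce^{-cr}\sum_{x'\in\Omega}\mathbb E|G_{x'y}|^p\le\tfrac12\max_{x'\in\Omega}\mathbb E|G_{x'y}|^p .$$

By (B) these moments are uniformly bounded, so iteration gives exponential decay. The bound is uniform for spectral parameters near $E$. Compactness of $I$ now proves (3).

### 3. Spectral consequences

For independent site energies with a bounded, compactly supported density, a bound of the form (3) implies exponential decay of the mean eigenfunction correlator in the interior of $I$ [13, Chapter 7]. This decay gives assertion 2 and pure point spectrum there, with exponentially decaying eigenprojections.

Exhaust the interior of $\Sigma$ by compact intervals. By spectral averaging, the two endpoints of $\Sigma$ almost surely carry no spectral weight. So the whole spectrum is pure point.

Jakšić and Last [14] proved the following for absolutely continuous site energies. If the cyclic subspaces of the vectors $\delta_x$ are pairwise non-orthogonal, then each $\delta_x$ is almost surely cyclic for the singular part of $H$.

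Their hypothesis holds here. If $x,y$ are at graph distance $k$, then $\langle\delta_y,H^k\delta_x\rangle$ is the number of shortest paths between them, which is positive. Hence $\delta_0$ is cyclic for $H$. In particular the eigenvalues are simple, and assertions 1 and 3 follow. ∎

# IV. COMPARISON BETWEEN THE THREE LATTICES

Apart from periodicity, planar growth and bounded degree, the geometry enters the proof only through the chambers of Sec. III A. These are squares for the square lattice and equilateral triangles for the other two. The number of nearest neighbors affects the constants but not the conclusion. In all three cases the critical disorder is zero.

The theorem does not conflict with a plateau of $D^n$ in a finite computation. At $W=0$, every vector $H^n\delta_0$ is invariant under the lattice symmetries fixing the origin. If $v_1=\delta_y$ and the orbit of $y$ has $k\ge2$ sites, then

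$$D^n\ge\sqrt{1-1/k}\qquad\text{for all }n .$$

For fixed $n$, the distance $D^n$ is continuous in the potential at $V=0$, because the vectors in (2) are linearly independent. Any run of fixed length will therefore show a plateau at small enough $W$. The limits $n\to\infty$ and $W\to0$ do not commute, so such a plateau cannot establish extended states.

# V. CONCLUSIONS AND FUTURE WORK

The Anderson model on the honeycomb, triangular, and square lattices is exponentially localized at every nonzero disorder, for the uniform law and for every density in the class of Sec. II A. The limiting distance of the spectral approach is zero in all three geometries.

Several questions remain open here. The argument gives no useful bound on the localization length, and assertion 2 does not cover the two spectral edges. Periodic graphs without separating mirror lines would need a different resonant cell. Finally, the proof uses the density $\rho$ throughout, so it does not apply to Bernoulli disorder or to quantum percolation.
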